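\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}
\newcommand{\sK}{\mathsf K}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{covol}

\begin{document}

\title[The sup-norm problem for ${\rm PGL}(n)$]{The sup-norm problem for ${\rm PGL}(n)$ beyond the Iwaniec--Sarnak exponent}
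\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a fixed compact set, an $L^2$-normalized Hecke--Maa{\ss} cusp form for ${\rm SL}_n(\Z)$ of Laplace eigenvalue $\lambda$ is bounded by a constant times $\lambda^{\frac{n(n-1)}{8}(1-\frac{1+c}{4n-2})}$, where $c>0$ does not depend on $n$. Temperedness is not assumed. For $n=4$ the exponent is smaller than $39/28$. The value $c=0$ gives the analogue of the Iwaniec--Sarnak exponent $5/24$. We pass it by finding cancellation on the geometric side of the amplified pre-trace formula.
\end{abstract}

\maketitle

\section{Introduction}

The sup-norm measures how strongly an automorphic form can concentrate near a point. Let $\mathcal H_n={\rm SL}_n(\R)/{\rm SO}(n)$, and let $F$ be an $L^2$-normalized Maa{\ss} cusp form on ${\rm SL}_n(\Z)\backslash\mathcal H_n$ with Laplace eigenvalue $\lambda_F$. On a compact set $\Omega$, local harmonic analysis gives Sarnak's bound \cite{Sa}
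\begin{equation}\label{generic}
\|F|_\Omega\|_\infty\ll\lambda_F^{n(n-1)/8}.
\end{equation}
For large $n$ this fails near the cusps, by work of Brumley and Templier \cite{BT}. The sup-norm problem is to lower the exponent in \eqref{generic} when $F$ is also a Hecke eigenform.

Iwaniec and Sarnak \cite{IS} reduced the exponent for $n=2$ from $1/4$ to $5/24+\varepsilon$. In higher rank, power savings were found by Blomer and Pohl \cite{BP} for ${\rm Sp}(4)$ and by Holowinsky, Nowland, Ricotta and Royer \cite{HNRR} for $n=3$. Our starting point is the theorem of Blomer and Maga \cite{BM1} for $n=4$. It gives the exponent $3/2-\delta$, with an unspecified $\delta>0$, for forms tempered at infinity. They then treated all $n$ in \cite{BM2}, and Marshall \cite{Ma1} covered many other groups. Gillman \cite{Gi} made \cite{BM2} explicit, with a saving $\gg n^{-Cn^6}$. Recently Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM} obtained an unspecified saving for minimal weight vectors in all cuspidal representations of level one.

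These savings are far from what the method of \cite{IS} suggests. If every counting problem in that method had its expected answer, the exponent would be $\frac{n(n-1)}8(1-\frac1{4n-2})$; see Section \ref{methods}. We reach this benchmark for every $n$, and we then enlarge the saving by a factor that is independent of $n$.

\begin{theorem}\label{thm1}
There is an absolute constant $c_0>0$ with the following property. Let $n\geq2$, and let $\Omega\subset{\rm SL}_n(\Z)\backslash\mathcal H_n$ be compact. Then every $L^2$-normalized Hecke--Maa{\ss} cusp form $F$ for ${\rm SL}_n(\Z)$ satisfies
$$\|F|_\Omega\|_\infty\ll_{n,\Omega}\lambda_F^{\frac{n(n-1)}8\left(1-\frac{1+c_0}{4n-2}\right)}.$$
In particular, for $n=4$ we have $\|F|_\Omega\|_\infty\ll_\Omega\lambda_F^{\frac32-\frac3{28}-\delta}$ for some $\delta>0$.
\end{theorem}

The proof also gives a bound that improves near the walls of the Weyl chamber, and improves further if enough Hecke eigenvalues are not small. Let $\mu=(\mu_1,\dots,\mu_n)$ be the spectral parameter of $F$, and let $\lambda_F(p)$ be its normalized Hecke eigenvalues. Put
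$$d=\frac{n(n-1)}2,\qquad T=2+2\|\mu\|\asymp\lambda_F^{1/2},\qquad E=\prod_{a<b}\frac{T}{1+|\mu_a-\mu_b|}\geq1 .$$

\begin{theorem}\label{thm2}
Let $0<\varepsilon<1$. Put $\omega=2$ if $|\lambda_F(p)|>1/2$ for at least half of the primes in $[T^\varepsilon,2T^\varepsilon]$, and put $\omega=1$ otherwise. Then
$$\|F|_\Omega\|_\infty^2\ll_{n,\Omega,\varepsilon}T^{d-\delta_\omega+O_n(\varepsilon)}E^{-1/2},\qquad \delta_1=\frac{d}{4n-2},\quad\delta_2=\frac{n-1}4 .$$
\end{theorem}

The constant $c_0$ is very small, and we have not computed it. The saving in Theorem \ref{thm1} is linear in $n$, while the exponent in \eqref{generic} is quadratic. We do not obtain a saving of order $n^2$, and we are far from the bound $\lambda_F^\varepsilon$ that is conjectured for $n=2$ in \cite{IS}.

\section{Methods and ingredients}\label{methods}

This section is informal. If most $\lambda_F(p)$ are small, one amplifies with the operators of eigenvalue about $|\lambda_F(p)|^2-1$. For an amplifier of length $L$, the identity contributes $T^d/L$ to the bound for $|F(g)|^2$. The archimedean kernel has size $T^{d/2}$ at a typical point, so the typical matrices contribute $L^{2n-2}T^{d/2}$ in absolute value. The two terms balance at $L=T^{\delta_1}$, which is the benchmark.

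To reach it, we must control the matrices with nearly repeated singular values, where the kernel is larger. We count rational matrices near the orthogonal group by the integral inequalities of Eskin, Margulis and Mozes \cite{EMM}, with concave weights as in \cite{KKLM}. All other counts follow by reading the pre-trace formula backwards, a device also used in \cite{BHMM}. The necessary bounds for spherical functions come from Opdam's first order system \cite{Op}. Such systems were used for the Dunkl kernel by R\"osler and de Jeu \cite{RJ} and by Langen \cite{La}. For regular parameters, sharp bounds for spherical functions are due to Marshall \cite{Ma2}.

To pass the benchmark we need cancellation among the typical matrices. Our amplifier is a product of many short sums over primes, so the geometric side is a bilinear form in many ways. For fixed $n$ we cover a short variable by rational curves in ${\rm SL}_n$ and apply van der Corput's method along them (Section \ref{curves}). This saves a small power of $T$. For large $n$ we need to save $T^{cn^2}$, and we do so by Weyl differencing in $\gg n^2$ variables at once (Section \ref{large}).

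\section{General set-up}

Let $G={\rm SL}_n(\R)$, $K={\rm SO}(n)$, $\Gamma={\rm SL}_n(\Z)$, $W=S_n$ and $D=d+n-1=\dim G/K$. We identify $\mathfrak a$ and $\mathfrak a^*$ with the vectors in $\R^n$ of sum zero, and write $h_{ij}=h_i-h_j$. For $x\in G$ let $h(x)\in\mathfrak a$ be the vector of logarithms of the singular values, in decreasing order. The numbers $h_{i,i+1}$ are its \emph{gaps}. We lift $\Omega$ to a compact subset of $G$, take $g\in\Omega$, and put $\gamma_g=(\det\gamma)^{-1/n}g^{-1}\gamma g$.

Let $\varepsilon>0$ and $P=T^\varepsilon$, and assume that $T$ is large. Implied constants may depend on $n,\Omega,\varepsilon$. The letters $c,C$ denote positive constants that depend only on $n$ and may change from line to line. We write $X\lle Y$ for $X\ll P^CY$.

We refer to \cite[Ch.\ IV]{He} for the spherical transform $\tilde f(\nu)=\int_Gf\phi_\nu$. Here
\begin{equation}\label{HC}
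\phi_\nu(x)=\int_Ke^{(i\nu-\varrho)({\rm Iw}(xk))}\,dk,
\end{equation}
where ${\rm Iw}$ is the Iwasawa projection for $G=KAN$ and $\varrho$ is the half-sum of positive roots. The Plancherel density is $\ll\prod_{a<b}(1+|\nu_{ab}|)$.

A Hecke operator is a real bi-$\Gamma$-invariant function $\cU$ on ${\rm GL}_n^+(\Q)$, supported on finitely many double cosets. It acts by $F\mapsto\sum_{\Gamma\gamma}\cU(\gamma)F(\gamma\,\cdot)$, with scalars acting trivially. Products are convolutions, and $\cU^*(\gamma)=\cU(\gamma^{-1})$. Let $F_\varpi$ run through the Hecke eigenforms in the spectral decomposition of $L^2(\Gamma\backslash G/K)$, including Eisenstein series. Their parameters $\nu_\varpi$ satisfy $\Im\nu_\varpi\ll1$ and $\bar\nu_\varpi\in W\nu_\varpi$. We write $\cU[\varpi]$ for the eigenvalue of $\cU$, and $d\mathfrak m=|F_\varpi(g)|^2d\varpi$. For $\cU=\cU^*$ and $f\in C_c^\infty(K\backslash G/K)$, the pre-trace formula is
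\begin{equation}\label{pt}
\int\tilde f(\nu_\varpi)\,\cU[\varpi]\dm=\sum_\gamma\cU(\gamma)f(\gamma_g).
\end{equation}

Fix a Paley--Wiener function $\psi_0$ that is non-negative on $\mathfrak a^*$, with $\psi_0(0)=1$. For $\nu_0\in\mathfrak a^*$ and $H\geq1$ put
$$\tilde f_{\nu_0,H}(\nu)=\Big(\sum_{w\in W}\psi_0\big(c(w\nu-\nu_0)/H\big)\Big)^2,$$
with $c$ small. On the spectrum the inner sum is real, and replacing $\nu$ by $\Re\nu$ changes it by $O(c)$. Hence $\tilde f_{\nu_0,H}(\nu_\varpi)$ is always non-negative, and it is at least $1/4$ if $\|\Re\nu_\varpi-\nu_0\|\leq H$. By the Paley--Wiener theorem and spherical inversion,
\begin{equation}\label{test}
f_{\nu_0,H}(x)\ll H^{n-1}\prod_{a<b}(H+|(\nu_0)_{ab}|)\cdot\mathbf 1_{\|h(x)\|\leq1/(4H)}.
\end{equation}
Our main test function is $f=f_{\Re\mu,1}$. Up to an error smaller than any power of $T$,
\begin{equation}\label{super}
f(x)=\int_{\nu\in\mathfrak a^*,\ \|\nu-\Re\mu\|\leq P}\phi_\nu(x)\,d\mathfrak w(\nu),
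\end{equation}
where $\mathfrak w$ is a positive measure of mass $\ll T^d/E$.

\section{Spherical functions}

Opdam \cite{Op} constructed an analytic joint eigenfunction $G_{i\nu}$ of the Cherednik operators on $\mathfrak a$, with $G_{i\nu}(0)=1$. For the roots $2(e_i-e_j)$ with multiplicity $1/2$, its average over $W$ is $\phi_\nu(e^h)$; see \cite[\S\S2--3]{Sch}. Put $\Psi_w(h)=G_{i\nu}(wh)$, and let $s_{ij}$ be the transpositions. The eigenvalue equations read
\begin{equation}\label{ode}
\partial_\xi\Psi_w=i\nu(w\xi)\Psi_w-\frac12\sum_{i<j}\xi_{ij}\Big(\coth(h_{ij})(\Psi_w-\Psi_{ws_{ij}})\pm\Psi_{ws_{ij}}\Big)\qquad(\xi\in\mathfrak a),
\end{equation}
with signs that depend only on $w,i,j$.

\begin{lemma}\label{decay}
Let $h$ and $\Im\nu$ be bounded. Then
$$|\phi_\nu(e^h)|\leq\|\Psi(h)\|\ll\exp\Big(-\frac12\int_0^1\mathcal A(t)\frac{dt}t\Big),$$
where $\mathcal A(t)=\min_{w\in W}\#\{i<j:\ t\,|h_{ij}|\,|\Re\nu_{w(i)w(j)}|>1\}$.
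\end{lemma}

\textbf{Proof.} By continuity we may assume that $h$ is regular. Put $\theta_w=\Re\nu(wh)$. Along the ray $th$, the system \eqref{ode} gives
$$\Psi_w'=i\theta_w\Psi_w-\frac1{2t}\sum_{i<j}(\Psi_w-\Psi_{ws_{ij}})+O(\|\Psi\|).$$
The function $\mathcal E(t)=\|\Psi(th)\|^2$ has no zero, since the system is linear. Summing over unordered pairs, we get
$$(\log\mathcal E)'=O(1)-\frac1{t\mathcal E}\sum_{\{w,ws_{ij}\}}|\Psi_w-\Psi_{ws_{ij}}|^2 .$$
For a given pair let $\theta=\theta_w-\theta_{ws_{ij}}=\pm h_{ij}\Re\nu_{w(i)w(j)}$. We discard its term when $t|\theta|\leq1$, and we expand the square otherwise. The cross term $q=\Psi_w\overline{\Psi_{ws_{ij}}}/\mathcal E$ satisfies $|q|\leq1$ and $q'=i\theta q+O(1/t)$. So $\int_{1/|\theta|}^1q\,dt/t\ll1$ by partial integration. The remaining squares add up to at least $\mathcal A(t)\mathcal E$. Now integrate over $0<t\leq1$. \qed

\begin{cor}\label{kernel}
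Let $\nu$ be real with $\|\nu-\Re\mu\|\leq P$. Let $I\subseteq\{1,\dots,n-1\}$, and let $1/T\leq\rho_l\leq1$ for $l\in I$. Let $\cO$ be the set of pairs $i<j$ such that $[i,j)$ meets $I$, and put $\rho_{ij}=\max_{l\in I\cap[i,j)}\rho_l$. If $h$ is bounded and decreasing, and $h_{l,l+1}\geq\rho_l/4$ for $l\in I$, then
$$\phi_\nu(e^h)\lle E^{|I|/2}\prod_{(i,j)\in\cO}(T\rho_{ij})^{-1/2}.$$
\end{cor}

\textbf{Proof.} We have
$$\mathcal A(t)\geq\#\{(i,j)\in\cO:tT\rho_{ij}>4\}-\sum_{l\in I}\#\{a<b:t|\nu_{ab}|\rho_l\leq4<tT\rho_l\}.$$
Integrate against $dt/t$. The first term gives $\sum_\cO\log(T\rho_{ij})+O(1)$, and each $l$ costs at most $\log E+O(\log P)$. \qed

\begin{lemma}\label{asymp}
Let $Z\geq1$ and $J(h)=\prod_{i<j}\sinh h_{ij}$. Let $\nu$ be real, with $|\nu_{ab}|\geq T/Z$ for all $a<b$. There are numbers $c_w\ll Z^CT^{-d/2}$ such that, whenever all gaps of $h$ lie in $[1/Z,1]$,
$$\phi_\nu(e^h)=J(h)^{-1/2}\sum_{w\in W}c_we^{i\nu(wh)}+O(Z^CT^{-d/2-1}).$$
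\end{lemma}

\textbf{Proof.} Let $h^0$ have all gaps equal to $2$, and put $\xi=h^0-h$, so that $\xi_{ij}\asymp1$ for $i<j$. The functions $U_w=J^{1/2}e^{-i\nu(w\,\cdot)}\Psi_w$ are $\ll Z^CT^{-d/2}$ on the segment from $h$ to $h^0$, by Lemma \ref{decay}. They satisfy
$$\partial_\xi U_w=\frac12\sum_{i<j}\xi_{ij}(\coth h_{ij}\mp1)e^{i\nu(ws_{ij}h)-i\nu(wh)}U_{ws_{ij}}.$$
On the segment each exponential has frequency $\gg T/Z$. One partial integration gives $U_w(h)-U_w(h^0)\ll Z^CT^{-d/2-1}$. \qed

\section{Hecke operators}

Let $T(m)$ be the indicator function of the integral matrices of determinant $m$. Put $\cT_m=m^{-(n-1)/2}T(m)$ and $\lambda_\varpi(m)=\cT_m[\varpi]$. Then $\lambda_\varpi(p^j)$ is the complete homogeneous symmetric polynomial of degree $j$ in the Satake parameters, whose product is $1$. Let $\alpha_p\geq1$ be their largest absolute value. We have
\begin{equation}\label{adj}
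\cT_p^*\cT_p=\cS_p+(1+p^{-1}+\dots+p^{1-n}),
\end{equation}
where $\cS_p$ is $p^{1-n}$ times the indicator function of $\Gamma\,{\rm diag}(p,1,\dots,1,p^{-1})\,\Gamma$. Let $\den\gamma$ be the index of $\{x\in\Z^n:x\gamma\in\Z^n\}$ in $\Z^n$.

\begin{lemma}\label{coef}
Let $m_1\asymp m_2$ have $O(1)$ prime factors. Then $\cT_{m_1}^*\cT_{m_2}$ is supported on the $\gamma$ with $\det\gamma=m_2/m_1$ and $\den\gamma\mid m_1$, and its value at $\gamma$ is $\ll(\den\gamma)^{1-n}$. For squarefree $m$, the part of $\cT_m^*\cT_m$ with $\den\gamma=m$ is $\prod_{p\mid m}\cS_p$.
\end{lemma}

\textbf{Proof.} The value of $T(m_1)^*T(m_2)$ at $\gamma$ counts the factorizations $\gamma=\alpha^{-1}\beta$ into integral matrices of determinants $m_1,m_2$, modulo $\Gamma$. They correspond to the sublattices $\Z^n\alpha$ of index $m_1/\den\gamma$ in $\{x\in\Z^n:x\gamma\in\Z^n\}$. There are $\ll(m_1/\den\gamma)^{n-1}$ of these. The last claim follows from \eqref{adj}. \qed

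\medskip
The next lemma deals with repeated primes. Part (a) is familiar from density theorems such as \cite{Bl}, and inequalities like (b) appear in \cite{GPRY}. We write $e_r$ for the elementary symmetric polynomials.

\begin{lemma}\label{newton}
{\rm (a)} For $r\geq0$ we have $\alpha_p^r\ll_r\sum_{l=r}^{r+n-1}|\lambda_\varpi(p^l)|$.

{\rm (b)} If $z=(z_p)$ is a finite family of complex numbers with sum $S$, then
$$|S^r-r!\,e_r(z)|\leq\tfrac12|S|^r+O_r\Big(\Big(\sum_p|z_p|^2\Big)^{r/2}\Big).$$
\end{lemma}

\textbf{Proof.} If $n$ consecutive coefficients of $\prod_{i\leq n}(1-x_iX)^{-1}$ vanish, then so do all later ones, and hence all $x_i=0$. Part (a) follows by compactness and homogeneity, since $\alpha_p\geq1$. By Newton's identities, the left side of (b) is $\ll_r\sum_{a\leq r-2}|S|^a\|z\|_2^{r-a}$. Now apply Young's inequality. \qed

\section{Diophantine lemmas}

We count rational matrices near an orthogonal group through their graphs in $\R^{2n}=\R^n\times\R^n$. Let $\sK={\rm O}(n)\times{\rm O}(n)$. Let $\sa_X$ multiply the vectors $(x,x)$ by $1/X$ and the vectors $(x,-x)$ by $X$. Both $\sK$ and $\sa_X$ lie in ${\rm O}(n,n)$.

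\begin{lemma}\label{local}
Let $0<j<2n$, $0\leq s\leq n-1+|n-j|$ and $Y\geq2$. Every decomposable unit vector $v\in\wedge^j\R^{2n}$ satisfies
$\int_\sK\|\sa_Y\sk v\|^{-s}d\sk\ll(\log Y)^n$.
\end{lemma}

\textbf{Proof.} By duality and H\"older's inequality we may assume that $j\leq n$ and $s=2n-1-j$. Let $U$ be the subspace defined by $v$. Then $\|\sa_Y\sk v\|^{-s}$ is a constant times the volume of the set of $z\in U^s$ with $\|\sa_Y\sk z\|\leq1$. Write $z=(z_1,z_2)$ with $s\times n$ matrices $z_i$, and $\sk=(k_1,k_2)$. The condition implies $\|z\|\leq Y$ and $\|z_1k_1-z_2k_2\|\ll1/Y$.

Let $\sigma_1\geq\sigma_2\geq\cdots$ be the $\min(j,s)$ singular values of $z$. If the last inequality holds for some $\sk$, then $z_1$ has singular values $\sigma_i/\sqrt2+O(1/Y)$. The measure of such $\sk$ is at most that of $\{k:\|z_1k-z_1\|\ll1/Y\}$. Choosing the images of the singular vectors one at a time, we find that this is $\ll\prod_i(1+Y\sigma_i)^{i-n}$.

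Now restrict to a dyadic range $\sigma_i+1/Y\asymp t_i\leq Y$. By the Jacobian of the singular value decomposition, these $z$ have volume $\ll\prod_it_i^{s+j+1-2i}=\prod_it_i^{2(n-i)}$. So each range contributes $\ll\prod_i(t_i/Y)^{n-i}\leq1$. \qed

\medskip
For a unimodular lattice $\cL\subset\R^{2n}$, let $e^{-A_j}$ be the least covolume of a sublattice of rank $j$. Put $w_j=2n-2-|n-j|$ for $0<j<2n$, and $w_0=w_{2n}=0$. This sequence is concave. Given $R>0$, let $u(\cL)$ be the least $u\geq0$ such that
\begin{equation}\label{defu}
A_j\leq uw_j+Rj(2n-j)\qquad(0\leq j\leq2n).
\end{equation}

\begin{lemma}\label{margulis}
There is $R=R(n,\varepsilon)$ such that, for $X\geq1$ and $\cL$ in a compact set,
$$\int_\sK\exp\big(2(n-1)^2u(\sa_X\sk\cL)\big)\,d\sk\ll X^\varepsilon.$$
\end{lemma}

\textbf{Proof.} Let $Y$ be a large constant, $R=4n\log Y$ and $\Theta=\exp(2(n-1)^2u)$. The map $\sa_Y\sk$ changes covolumes by a factor at most $Y^n$. So an index $j$ can cause $u$ to grow only if \eqref{defu} is within $R/2$ of equality at $j$.

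For such $j$, concavity gives $2A_j-A_{j-1}-A_{j+1}\geq R$. By Minkowski's second theorem, the $(j+1)$-st successive minimum then exceeds the $j$-th by a factor $\gg Y^{4n}$. Thus one primitive sublattice of rank $j$ has smaller covolume than all others by a factor $\gg Y^{4n}$, and it remains the minimizer after we apply $\sa_Y\sk$. Let $v_j\in\wedge^j\R^{2n}$ be the corresponding unit vector. Summing over these $j$, we obtain
$$\Theta(\sa_Y\sk\cL)\leq\Theta(\cL)\Big(1+\sum_j\|\sa_Y\sk v_j\|^{-2(n-1)^2/w_j}\Big).$$
Since $2(n-1)^2\leq w_j(n-1+|n-j|)$, Lemma \ref{local} applies. By iteration, the mean of $\Theta(\sa_Y\sk_r\cdots\sa_Y\sk_1\sk\cL)$ over $\sk,\sk_1,\dots,\sk_r$ is at most $(C\log^nY)^r\Theta(\cL)$.

Restrict to $\|\sk_i-1\|\leq1/10$ for all $i$, a set of measure $c^r$. Each $\sa_Y\sk_i$ then preserves the cone of vectors within angle $\pi/4$ of $\{(x,-x)\}$, and expands them by at least $Y/2$. So the $n$ largest singular values of the product lie in $[(Y/2)^r,Y^r]$. By the Cartan decomposition of ${\rm O}(n,n)$, the product lies in $\sK b\,\sa_{Y^r}\sK$ with $\|b^{\pm1}\|\leq2^r$, and $b$ changes $\Theta$ by a factor at most $C^r$. Hence
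$$\int_\sK\Theta(\sa_{Y^r}\sk\cL)\,d\sk\leq(C\log^nY)^r\Theta(\cL).$$
Choose $Y$ with $C\log^nY\leq Y^\varepsilon$, and $r$ with $Y^r\leq X<Y^{r+1}$. \qed

\medskip
Given any linear coordinates $(x,y)\in\R^n\times\R^n$, call a sublattice \emph{special} if it spans the graph of a linear map of determinant $\pm1$.

\begin{lemma}\label{schubert}
Let $u=u(\cL)$. The number of primitive sublattices $\Lambda\subset\cL$ of rank $n$ and covolume $O(1)$ is $\ll(1+u)^ne^{(2(n-1)^2+n-2)u}$. The number of special ones is $\ll(1+u)^ne^{2(n-1)^2u}$.
\end{lemma}

\textbf{Proof.} We suppress terms $O(1)$ in logarithms. Take a reduced basis of $\cL$, with lengths $e^{\ell_1}\leq\dots\leq e^{\ell_{2n}}$, and let $\cL_j$ be spanned by its first $j$ vectors. Then $A_j=-\ell_1-\dots-\ell_j\leq uw_j$.

Fix the set $I=\{i_1<\dots<i_n\}$ of indices at which the rank of $\Lambda\cap\cL_j$ jumps, and put $\Lambda_k=\Lambda\cap\cL_{i_k}$. We attach to $I$ the Young diagram whose row number $n+1-k$ has length $i_k-k$. The box in row $a$ and column $b$ is denoted by $(a,b)$. If the diagram is empty, then $\Lambda=\cL_n$. Otherwise write
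$$\cov\Lambda_k/\cov\Lambda_{k-1}=e^{\ell_{i_k}+x_k}.$$
Then $x_k\geq0$ and $\sum_kx_k\leq-\sum_{i\in I}\ell_i$. Also $x_k=0$ if $i_k=k$. We fix the $x_k$ up to $O(1)$, which can be done in $\ll(1+u)^n$ ways.

The lattice $\cL_{i_k}/\Lambda_{k-1}$ has rank $i_k-k+1$ and is generated by vectors of length $\ll e^{\ell_{i_k}}$. So the number of choices for $\Lambda_k$, given $\Lambda_{k-1}$, is
$$\ll e^{(i_k-k+1)(\ell_{i_k}+x_k)}\cov\Lambda_{k-1}/\cov\cL_{i_k}.$$
In the logarithm of the product, $x_k$ has coefficient $(i_k-k)+(n+1-k)$. This is $a+b$ for the last box $(a,b)$ of its row. Let $t$ be the maximum of $a+b$ over all boxes. Then the logarithm of the count is at most
$$\Xi(I,t)=\sum_{i\in I}\ \sum_{j<i,\ j\notin I}(\ell_i-\ell_j)-t\sum_{i\in I}\ell_i .$$
Removing a corner box $(a,b)$ replaces some $j+1\in I$ by $j$. This increases $\Xi$ by $(t+1-a-b)(\ell_{j+1}-\ell_j)\geq0$.

Choose a box with $a+b=t$, and shrink the diagram to the $a\times b$ rectangle. This gives $\Xi\leq aA_{n+b}+bA_{n-a}$. If $a,b<n$, this is at most
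$$\big(2(n-1)^2-2(n-1-a)(n-1-b)\big)u\leq2(n-1)^2u.$$
If $b=n$, it is at most $n(2n-2-a)u$, and similarly if $a=n$. The first claim follows. So does the second, unless $(1,n)$ and $(n,1)$ are the only possible choices of $(a,b)$. In that case $t=n+1$.

If both of these boxes occur, we shrink the diagram to the hook $I=\{2,\dots,n,2n\}$. This gives $\Xi\leq(n-1)A_n\leq2(n-1)^2u$.

Suppose that only $(1,n)$ occurs and that $\Lambda$ is special. A basis $(x_i,y_i)$ of $\Lambda$ satisfies $\det(y_i)=\pm\det(x_i)\neq0$. Given $\Lambda_{n-1}$, this confines the last generator to two hyperplanes of $\cL/\Lambda_{n-1}$. Translating a hyperplane by multiples of a generator of length $\ll e^{\ell_{2n}}$ outside it, we save a factor $e^{x_n}$ in the last step of the count. So we may replace $t$ by $n$. Shrinking the diagram to its first row then gives
$$\Xi(I,n)\leq(n-1)A_{n-1}+A_{2n-1}\leq2(n-1)^2u.$$
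If only $(n,1)$ occurs, we pass to the annihilator of $\Lambda$ in the dual lattice, with the dual basis in reverse order. This transposes the diagram. It preserves the covolume, the property of being special, and the bounds $A_j\leq uw_j$. So the previous case applies. \qed

\begin{cor}\label{count}
Let $M\geq1$. Consider the $\gamma\in{\rm GL}_n^+(\Q)$ with $\den\gamma\leq M$ and $\|h(\gamma_g)\|\ll M^{-2/n}$. There are $\ll M^{n-1+\varepsilon}$ of them with $\det\gamma=1$, and $\ll M^{n+\varepsilon}$ with $\det\gamma\asymp1$.
\end{cor}

\textbf{Proof.} Put $X=M^{1/n}$. First suppose that $(\det\gamma)^{1/n}=b+O(X^{-2})$ for a given $b\asymp1$. Let $\cL=\{(b^{1/2}xg,b^{-1/2}yg):x,y\in\Z^n\}$. The equation $y=x\gamma$ defines a primitive sublattice $\Lambda$ of rank $n$, which determines $\gamma$. Its vectors have the form $(\xi,\xi k+O(X^{-2}|\xi|))$ for some $k\in K$.

If $\sk=(k_1,k_2)$ satisfies $\|k_1-kk_2\|\leq X^{-2}$, then $\cov(\sa_X\sk\Lambda)\ll X^{-n}\den\gamma\leq1$. These $\sk$ have measure $\gg X^{-2d}=M^{1-n}$. So the number of $\gamma$ is at most $O(M^{n-1})$ times the mean over $\sk$ of the count in Lemma \ref{schubert} for $\sa_X\sk\cL$. Since $A_j\leq\min(j,2n-j)\log X+O(1)$, we have $u(\sa_X\sk\cL)\leq\log X+O(1)$. Lemma \ref{margulis} now gives the first bound.

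In the second case we lose a factor $e^{(n-2)u}\ll X^{n-2}$, and we need $O(X^2)$ values of $b$. \qed

\section{A general amplification scheme}\label{amp}

Let $\omega$ be as in Theorem \ref{thm2}. If $\omega=1$, we keep the primes $p\in[P,2P]$ with $|\lambda_F(p)|\leq1/2$. If $\omega=2$, we keep a positive proportion of them for which $|\lambda_F(p)|>1/2$ and $\lambda_F(p)$ lies in a fixed quadrant. We divide these primes into $k\ll1$ sets $\mathcal P_i$ of nearly equal size, and put
$$B_i=\sum_{p\in\mathcal P_i}\cS_p\quad(\omega=1),\qquad B_i=\sum_{p,q\in\mathcal P_i}\cT_p^*\cT_q\quad(\omega=2).$$
These operators are self-adjoint, have non-negative coefficients, and have degree $\ll P^{n-1+\omega}$. Their eigenvalues on $F$ have absolute value $\gg(P/\log P)^\omega$. Define
$$\sigma=\prod_{i=1}^k(P^{1-n-\omega}B_i)^2,\qquad L=P^k,\qquad N=L^{4/n},\qquad\kappa=n-1-\frac{\omega n}4\geq0 .$$
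By the choice of $k$, we can prescribe $N\in[1,T]$ up to a factor $P^2$. Since $\sigma[\varpi]\geq0$ and $L^{2n-2}=N^d$, formula \eqref{pt} gives
\begin{equation}\label{start}
|F(g)|^2\lle N^d\sum_\gamma\sigma(\gamma)f(\gamma_g).
\end{equation}

\begin{lemma}\label{mean}
For $H\geq1$ we have $\displaystyle\int_{\|\nu_\varpi\|\leq H}\sigma[\varpi]\dm\lle H^\kappa\max(1,H/N)^{D-\kappa}$.
\end{lemma}

\textbf{Proof.} Write $\langle\cU\rangle_H=\int\tilde f_{0,H}(\nu_\varpi)\,\cU[\varpi]\dm$. By \eqref{pt} and \eqref{test},
$$\langle\cU\rangle_H\ll H^D\sum_{\|h(\gamma_g)\|\leq1/H}|\cU(\gamma)|.$$
Let $0\leq j\leq k$ and $P^{4j/n}\leq H$, and let $p$ run over one of the sets $\mathcal P_i$. We split the sum into dyadic ranges of $\den\gamma$. Lemma \ref{coef} and Corollary \ref{count} give
$$\langle e_{2j}(\cS_p)\rangle_H\lle H^D,\qquad\langle e_{2j}(\cT_p)^*e_{2j}(\cT_p)\rangle_H\lle P^{2j}H^D,\qquad\langle\cT_{p^l}^*\cT_{p^l}\rangle_{P^2H}\lle H^D$$
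for $l<2j+n$. The last bound holds for all larger $H$ too. So Lemma \ref{newton}(a) yields $\int\tilde f_{0,H}\,\alpha_p^{4j}\dm\lle H^D$.

We have $\lambda_\varpi(p)\ll\alpha_p$ and $\cS_p[\varpi]\ll\alpha_p^2$. By Lemma \ref{newton}(b) with $r=2j$ and H\"older's inequality, the eigenvalues satisfy
\begin{align*}
B_i^{2j}&\leq2(2j)!\,e_{2j}(\cS_p)+O\Big(P^{j-1}\sum_p\alpha_p^{4j}\Big)&&(\omega=1),\\
B_i^{2j}&\ll|e_{2j}(\cT_p)|^2+P^{2j-1}\sum_p\alpha_p^{4j}&&(\omega=2).
\end{align*}
Hence $\langle B_i^{2j}\rangle_H\lle P^{\omega j}H^D$. Moreover $\sigma[\varpi]\ll\sum_i(P^{1-n-\omega}B_i[\varpi])^{2j}$, because each factor of $\sigma$ is bounded. So the integral in the lemma is $\lle(P^{4j/n})^{\kappa-D}H^D$. Take $j$ as large as possible. \qed

\medskip
We now divide the support of $f$ into \emph{boxes of resolution $1/H$}. A box $\cB$ is given by numbers $\rho_i\in\{1/H,2/H,4/H,\dots\}\cap[0,1]$ for $1\leq i<n$. We call $i$ \emph{open} if $\rho_i>1/H$. The box consists of the $x$ for which $h=h(x)$ satisfies $h_{i,i+1}\leq\rho_i$ for all $i$, and $h_{i,i+1}>\rho_i/2$ for open $i$.

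Put $\rho_{ij}=\max_{i\leq l<j}\rho_l$ and $V=\prod_i\rho_i\prod_{i<j}\rho_{ij}$. Let $s$ be the number of open indices, let $\cO$ be the set of pairs with $\rho_{ij}>1/H$, and let $m=|\cO|$. The open indices cut $\{1,\dots,n\}$ into $s+1$ parts, so
\begin{equation}\label{ms}
m\geq\tfrac12sn+\tfrac12s(n-1-s).
\end{equation}

Let $\chi_\cB(h)$ be a product of smooth cutoffs in the variables $h_{i,i+1}/\rho_i$. We take it equal to $1$ within distance $c/H$ of $\cB$, and supported where $h_{i,i+1}\leq2\rho_i$ for all $i$ and $h_{i,i+1}\geq\rho_i/4$ for open $i$. Convolving $\chi_\cB(h(x))$ with a smooth radial bump of radius $c/H$ and mass $1$ gives a majorant of $\cB$. By \eqref{pt}, for every $A$,
\begin{equation}\label{back}
\sigma(\cB):=\sum_{\gamma_g\in\cB}\sigma(\gamma)\ll_A\int\sigma[\varpi]\,|\tilde\chi_\cB(\nu_\varpi)|\Big(1+\frac{\|\nu_\varpi\|}H\Big)^{-A}\dm,
\end{equation}
where $\tilde\chi_\cB(\nu)=\int_{\mathfrak a^+}\chi_\cB(h)\phi_\nu(e^h)J(h)\,dh$. Note that $\int_{\mathfrak a^+}\chi_\cB J\ll V$.

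\begin{lemma}\label{boxes}
A box of resolution $1/N$ satisfies $\sigma(\cB)\lle V\prod_i\rho_i^{-\kappa/(n-1)}$.
\end{lemma}

\textbf{Proof.} By \eqref{back} and Lemma \ref{mean}, it suffices to show that
\begin{equation}\label{FT}
\tilde\chi_\cB(\nu)\ll V\prod_i(1+Q\rho_i)^{-\kappa/(n-1)},\qquad Q=\min(\|\nu\|,N).
\end{equation}
Only open indices matter here, and we may assume that $\|\nu\|$ is large.

Suppose first that $n-1$ of the numbers $\Re\nu_a$ lie in an interval of length $c\|\nu\|$, with $c$ small. Then every non-empty proper subsum of $\nu$ has size $\gg\|\nu\|$. Let $\rho_i$ be maximal, and let $\xi$ be the direction that changes only the $i$-th gap. Then $|\nu(w\xi)|\gg\|\nu\|$ for all $w$. Moreover, \eqref{ode} and $\partial_\xi J/J$ involve only differences $h_{ab}\gg\rho_i$. We solve \eqref{ode} for the term $i\nu(w\xi)\Psi_w$ and integrate by parts repeatedly. There are no boundary terms, and each step gains a factor $\|\nu\|\rho_i$. This proves \eqref{FT} in this case.

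Otherwise $n\geq3$, and the $\Re\nu_a$ fall into groups of size at most $n-2$, at mutual distance $\gg\|\nu\|$. Join two indices if they lie in different groups. For $n=3$ this graph is a triangle. For $n\geq4$ it contains a complete bipartite graph $K_{a,n-a}$ with $2\leq a\leq n-2$. In both cases we have a connected edge-transitive spanning subgraph with at least $3n/2-2\geq2\kappa$ edges.

A partition of the vertices into $r+1$ parts separates at least $r$ edges of any spanning tree. Averaging over automorphisms, we see that it separates at least $2\kappa r/(n-1)$ edges of the subgraph. Hence
$$\mathcal A(t)\geq\frac{2\kappa}{n-1}\#\{i:tQ\rho_i>C\}$$
on the support of $\chi_\cB$, and Lemma \ref{decay} gives \eqref{FT}. \qed

\medskip
Put $\vartheta=\omega/(2n-2)$, and define $R$ by $N^{2+2\vartheta}=RT$. Then
$$L^\omega=(RT)^{\delta_\omega},\qquad N^dL^\omega=(RT)^{d/2},\qquad1-\frac\kappa{n-1}=\frac{\vartheta n}2 .$$
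By \eqref{super} and Corollary \ref{kernel}, the terms of a box $\cB$ contribute to \eqref{start}, in absolute value,
\begin{equation}\label{contr}
\lle N^dT^dE^{s/2-1}\sigma(\cB)\prod_\cO(T\rho_{ij})^{-1/2}.
\end{equation}
At resolution $1/N$ we insert Lemma \ref{boxes}, drop the factors $\rho_i^{\vartheta n/2}$ with $i$ open, and use \eqref{ms}. We obtain
\begin{equation}\label{final}
\lle\frac{T^{d-\delta_\omega}}{ER^{\delta_\omega}}\cdot E^{s/2}R^{m/2}\cdot\Big[N^{-\vartheta s(n-1-s)/2}\prod_\cO\rho_{ij}^{1/2}\Big].
\end{equation}
The bracket is at most $1$. If $s\geq1$, it is at most $(\min_i\rho_i)^{\vartheta/2}$. The number of boxes is $\lle1$.

\medskip
\textbf{Proof of Theorem \ref{thm2}.} Note that $\delta_\omega\leq n/4$. If $E\geq T^{n/2}P^{-3n}$, the unamplified bound $|F(g)|^2\ll T^d/E$ from \eqref{pt} and \eqref{test} suffices. Otherwise take $R=E^{-2/n}$, up to a factor $P^C$. Then $E^{s/2}R^{m/2}\lle1$ by \eqref{ms}, and \eqref{final} is $\lle T^{d-\delta_\omega}E^{-1/2}$. \qed

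\medskip
To take $R$ larger than $1$, we need the following estimate. It is proved in Section \ref{curves}.

\begin{lemma}\label{cancel}
There is $c=c(n)>0$ with the following property. Let $\omega=1$ and $N\geq T^{1/4}$, and let $\nu$ be real with $\|\nu\|\asymp T$. Let $\chi$ be a function on $\mathfrak a$ with $|\chi|\leq1$ and Lipschitz constant at most $T^c$, supported where all gaps lie in $[T^{-c},1]$. Then
$$\sum_\gamma\sigma(\gamma)\chi(h(\gamma_g))e^{i\nu(h(\gamma_g))}\lle T^{-c}.$$
\end{lemma}

\textbf{Proof of Theorem \ref{thm1} with $c_0$ depending on $n$.} We must save more than $\delta_1$ in the exponent of $|F(g)|^2$. Let $\eta>0$ be small. If $\omega=2$ or $E>T^\eta$, then Theorem \ref{thm2} suffices, since $\delta_2\geq\frac32\delta_1$. Otherwise take $R=T^\eta$.

Let $Z$ be a small power of $T$. Let $\chi$ be a smooth cutoff that is supported where all gaps lie in $[1/Z,1]$, and equals $1$ where they lie in $[2/Z,1/2]$. We estimate $(1-\chi)f$ by \eqref{final}; only boxes with $\min_i\rho_i\ll1/Z$ occur. For $\chi f$ we use \eqref{super}, Lemma \ref{asymp} and Lemma \ref{cancel}, noting that $|\nu_{ab}|\gg T/E$. Since $N^dT^{d/2}=T^{d-\delta_1}R^{d/2-\delta_1}$, we arrive at
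$$|F(g)|^2\lle T^{d-(1+\eta)\delta_1}\Big(1+T^{C\eta}\big(Z^{-\vartheta/2}+Z^CT^{-c}\big)\Big).$$
We first choose $Z$ so that $Z^{-\vartheta/2}+Z^CT^{-c}$ is at most a negative power of $T$. Then we choose $\eta$, and finally $\varepsilon$. \qed

\medskip
It remains to find one value of $c_0$ that works for all large $n$. This is done in Section \ref{large}.

\section{Exponential sums along rational curves}\label{curves}

In this section we prove Lemma \ref{cancel}. Choose $k'\leq k$ such that $X=P^{k'/n}$ equals $T^{1/40}$ up to a factor $P$. Write $\sigma=\sigma''\sigma'$ with $\sigma'=\prod_{i\leq k'}P^{-n}B_i$. Let $Y=T^c$. All exponents of $Y$ below depend only on $n$, and we take $c$ so small that these powers of $Y$ are dominated by the fixed powers of $X$ that occur.

Put $\varphi(z)=\chi(h(z))e^{i\nu(h(z))}$. Our sum is
$$\sum_{\Gamma y}\sigma'(y)U(y),\qquad U(y)=\sum_x\sigma''(x)\varphi(g^{-1}xyg).$$
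The number $U(y)$ is a value of the operator $\sigma''$, of degree $O(1)$, applied to a bounded Poincar\'e series. So $U(y)\ll1$, even with $\varphi$ replaced by the indicator function of a fixed compact set.

\medskip
\emph{Step 1: representatives.} We have $\sigma'(y)\leq X^{-n(2n-1)}$. On its support $\det y=1$, and $\ell=\den y\asymp X^n$ is squarefree with $O(1)$ prime factors.

A vector $v$ lies in a proportion at most $\gcd(v,\ell)/\ell$ of the sublattices of $\Z^n$ of index $\ell$. So only a proportion $O(Y^{-n})$ of them contain a non-zero vector shorter than $X/Y$. The others have a basis of length $\ll Y^{n-1}X$. We apply this to the factors of $T(\ell)^*T(\ell)=T(\ell)T(\ell)^*$. After discarding cosets of total $\sigma'$-mass $O(1/Y)$, each coset has a representative
$$y=\alpha^{-1}\beta,\qquad\det\alpha=\det\beta=\ell,\qquad\|\alpha\|,\|\beta\|\leq Y^CX,$$
with $\alpha,\beta$ integral. In addition, there is an integral $\alpha'$ of determinant $\ell$ and norm at most $Y^CX$ such that $y\alpha'$ is integral. We fix one pair $(\alpha,\beta)$ for each coset.

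\medskip
\emph{Step 2: curves.} Let $\mathbf e$ be the last standard column vector. The vectors ${\rm adj}(\alpha)\mathbf e$ and ${\rm adj}(\beta)\mathbf e$ depend only on the first $n-1$ rows of $\alpha$ and $\beta$. For each choice of these rows, Siegel's lemma gives integral row vectors $u,v$, not both zero, with
$$u\,{\rm adj}(\alpha)\mathbf e=v\,{\rm adj}(\beta)\mathbf e,\qquad|u|,|v|\ll(Y^CX)^{\frac{n-1}{2n-1}}\leq X^{1/2}.$$
Then $\alpha_t=\alpha+t\mathbf eu$ and $\beta_t=\beta+t\mathbf ev$ have the same determinant $\ell(1+bt)$, where $b=u\alpha^{-1}\mathbf e$.

We cut these lines into disjoint progressions of length $H=\lfloor X^{1/4}\rfloor$. If a progression contains one of our pairs, then all its members have equal determinants $\asymp X^n$ and norms $\ll Y^CX$. There are $\lle Y^CX^{n(2n-1)}$ such members in total. So our sum is
$$\lle Y^{-1}+Y^C\max\Big(\frac1H\sum_{|t|\leq H}|U(y_t)|^2\Big)^{1/2},\qquad y_t=\alpha_t^{-1}\beta_t,$$
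where the maximum is over our pairs $(\alpha,\beta)$. It suffices to show that the mean square is $\ll Y^{-A}$, for an integer $A=A(n)$ of our choice.

A direct computation gives
$$g^{-1}xy_tg=z\Big(1+\frac t{1+bt}\cN\Big),\qquad z=g^{-1}xyg,\qquad\cN=g^{-1}\beta^{-1}\mathbf e(v-uy)g .$$
The matrix $\cN$ has trace zero and rank at most one. It is non-zero. Indeed, $v=uy$ would give $0\neq u\in\Z^n\alpha$, because $\den y=\ell$, and $u$ is too short for this. As $(v-uy)\alpha'$ is integral, we obtain
$$Y^{-C}X^{-2}\leq\|\cN\|\leq r:=\max(|b|,\|\cN\|)\leq Y^CX^{-1/2}.$$
In particular, freezing $\chi$ at $t=0$ changes $U(y_t)$ by $O(X^{-1/5})$.

\medskip
\emph{Step 3: the phase.} Let $\Phi_z(t)=\nu(h(z(1+\frac t{1+bt}\cN)))$. Let $j$ be minimal such that $\lambda:=T\|\cN\|r^{j-1}\leq H^{-2}$. Then $20\leq j\leq90$ and $\lambda\geq H^{-11}$. Let $\partial$ be the left-invariant derivative along $\cN/\|\cN\|$, and put $\Phi^0(z)=\nu(h(z))/\|\nu\|$. For $z$ in the support of $\varphi$ and $|t|\leq H$, the chain rule gives
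\begin{equation}\label{jth}
\Phi_z^{(j)}(t)=\lambda\big(\Delta(z)+O(X^{-1/5})\big),\qquad\Delta=\sum_{i=1}^ja_i\partial^i\Phi^0,\qquad\max_i|a_i|\asymp1 .
\end{equation}

We claim that $\Delta$ is not constant on any open subset of the regular set $K\exp(\mathfrak a^+)K$. That set is connected and $\Delta$ is analytic on it, so it is enough to look near one wall. Choose $l$ with $\nu_l\neq\nu_{l+1}$. After an orthogonal conjugation, $\cN/\|\cN\|$ is the elementary matrix $E_{l,l+1}$. Let $z_0$ be a positive diagonal matrix with decreasing entries, of which only the $l$-th gap vanishes. At the point
$$z_0\exp\big(\tfrac\delta2(E_{ll}-E_{l+1,l+1})\big)(1+\delta sE_{l,l+1}),$$
the function $\delta^{-1}(\Phi^0-\Phi^0(z_0))$ tends to a non-zero multiple of $\sqrt{1+s^2}$ as $\delta\to0$, with all derivatives in $s$. Let $i$ be maximal with $a_i\neq0$. Then $\delta^{i-1}\Delta$ tends to a non-constant function of $s$, which proves the claim.

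Let $\mathcal R$ be the set of $z\in G$ whose consecutive singular values have ratios in $[1+1/Y,3]$. The function $\Delta$ is continuous and semialgebraic in $z\in\mathcal R$ and in the parameters $(a_i)$, $\nu/\|\nu\|$, $\cN/\|\cN\|$. These parameters range over a compact semialgebraic set. So the least oscillation of $\Delta$ on a ball of radius $Y^{-A}$ in $\mathcal R$, over all balls and parameters, is a positive semialgebraic function of $Y$. By \cite[\S2.6]{BCR} it exceeds $2Y^{-B}$ for large $Y$, for some $B=B(n,A)$.

Hence, for any $a\in\R$, the set $\mathcal D=\{z\in\mathcal R:|\Delta(z)-a|\leq Y^{-B}\}$ lies within $Y^{-A}$ of its boundary. The boundary is a bounded semialgebraic set of positive codimension and bounded complexity. The $\delta$-neighbourhood of such a set has volume $O(\delta)$, by \cite[Ch.\ 5]{YC}. So the $Y^{-A}$-neighbourhood of $\mathcal D$ has volume $O(Y^{-A})$.

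By \cite[Theorem 1.1]{COU}, the operator $\cS_p$ has norm $\ll p^{n-5/4}$ on the functions of mean zero in $L^2(\Gamma\backslash G)$. So $\sigma''$ has norm $\ll X^{-1/4}$ there. We apply it to the Poincar\'e series of the above neighbourhood, and average over a ball of radius $cY^{-A}$ about $yg$. This gives
\begin{equation}\label{noncon}
\sum_{x:\ g^{-1}xyg\in\mathcal D}\sigma''(x)\ll Y^{-A}+Y^{CA}X^{-1/4}\ll Y^{-A}.
\end{equation}

\medskip
\emph{Step 4: conclusion.} We expand $\sum_t|U(y_t)|^2$ into a sum over pairs $x,x'$, with corresponding points $z,z'$. By \eqref{noncon}, the pairs with $|\Delta(z)-\Delta(z')|\leq Y^{-B}$ have mass $O(Y^{-A})$. For every other pair, \eqref{jth} gives $|(\Phi_z-\Phi_{z'})^{(j)}|\asymp\lambda'$ on $[-H,H]$, for some $\lambda'\in[H^{-12},H^{-1}]$.

We split $t$ into residue classes modulo $q=\lfloor(\lambda'H)^{-1/(j-1)}\rfloor\leq H^{3/5}$. Each class gives a sum of length $H'\asymp H/q$, whose phase has $j$-th derivative $\asymp1/H'$. By van der Corput's test \cite[Theorem 5.13]{Ti}, such a sum is $\ll(H')^{1-2^{-j}}$. This saves a fixed power of $X$. The mean square is therefore $\ll Y^{-A}$, and Lemma \ref{cancel} follows. \qed

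\section{Large rank}\label{large}

In this section $n$ is large, $\omega=1$, and all $O$-constants in exponents are absolute. Let $0<\theta\leq10^{-4}$ and $Z=T^\theta$. We extend functions on $G$ to ${\rm GL}_n^+(\R)$ by homogeneity of degree zero. The \emph{gradient} of $\Phi$ at $x$ is the matrix $\xi$ for which $\tr(\xi B)$ is the linear part of $B\mapsto\Phi((1+B)x)$.

\begin{lemma}\label{weyl}
There are absolute constants $c_1,n_1>0$ with the following property. Let $n\geq n_1$ and $T^{1/2}\leq N\leq T^{0.501}$. Let $\psi$ be supported in a ball of radius $Z^{-6}$ within a fixed compact subset of $G$, and let $\Phi$ be a real function on the doubled ball. Suppose that $\nabla^j\psi\ll_jZ^{6j}$ and $\nabla^j\Phi\ll_jTZ^j$ for all $j$. Suppose also that at each point the gradient of $\Phi$ is within $O(T/Z^2)$ of a symmetric matrix whose $\lfloor n/4\rfloor$ largest eigenvalues exceed its $\lfloor n/4\rfloor$ smallest ones by at least $T/Z$. Then
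$$\sum_\gamma\sigma(\gamma)\psi(\gamma_g)e^{i\Phi(\gamma_g)}\lle T^{-c_1n^2}.$$
\end{lemma}

\textbf{Proof.} \emph{Step 1: a bilinear form.} We expand $\sigma$ by \eqref{adj}. It is $N^{-n^2/2}$ times a sum of $T^{O(n)}$ terms $O(1)\cdot X^{n-n^2}\cU^*\cU$. Here $\cU=T(p_1)\cdots T(p_j)$ and $X=(p_1\cdots p_j)^{1/n}\ll N^{1/2}$. Each prime occurs at most twice, so the values of $\cU$ are $\ll L=T^{O(n)}$. It suffices to bound sums
$$S=\sum_{\alpha,\beta}a(\alpha)a'(\beta)\,(\psi e^{i\Phi})(g^{-1}\alpha^{-1}\beta g),\qquad|a|,|a'|\leq1,$$
by $X^{n^2}N^{n^2/2}T^{-2c_1n^2}$. The coefficients are supported on integral matrices of determinant $X^n$. The matrix $\alpha$ runs over representatives modulo $\Gamma$, whose rows we take to be a reduced basis.

Let these rows have lengths $\asymp X_1\leq\dots\leq X_n$, where $\prod_i X_i=X^n$. There are $\lle1$ such profiles. For each profile there are $\ll X^{n^2}\prod_{i<j}X_i/X_j$ choices for $\alpha$, because each lattice has $\gg\prod_{i<j}X_j/X_i$ bases with rows of length $\ll X_i$. The rows of $\beta$ have length $\ll X_i$, so there are $\ll X^{n^2}$ choices for $\beta$. This trivial bound suffices if $X\leq T^{0.249}$.

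Put $Y=T^{1/10000}$, and call $i$ \emph{normal} if $X/Y\leq X_i\leq XY$. Since
$$\sum_{i<j}\log(X_j/X_i)\geq\frac n2\sum_i|\log(X_i/X)|,$$
the trivial bound also suffices if more than $n/8$ indices are not normal. So assume that $T^{0.249}\leq X\leq T^{0.251}$ and that at least $7n/8$ indices are normal.

We fix the other rows of $\alpha$ and $\beta$, and divide the entries of the normal rows into cubes of side $H=T^{0.06}$. In each cube that contributes, take a contributing point $(\alpha,\beta)$ as the origin. With $x=g^{-1}\alpha^{-1}\beta g$ we have
$$g^{-1}(\alpha+y)^{-1}(\beta+y')g=(1+A)^{-1}(1+B)x,\qquad A=g^{-1}\alpha^{-1}yg,\quad B=g^{-1}\alpha^{-1}y'gx^{-1}.$$
For real $y,y'$, the matrices $A,B$ range over all matrices with image in a fixed subspace $V$ of dimension at least $7n/8$. As $\alpha$ is reduced, the singular values of $y\mapsto A$ and $y'\mapsto B$ lie between $1/(XY)$ and $Y/X$, up to constants.

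Put $\Phi_x(A,B)=\Phi((1+A)^{-1}(1+B)x)$, and replace it by its Taylor polynomial of degree five. Since $TZ^6(HY/X)^6\leq1$, the remainder and $\psi$ are functions of $(y,y')/H$ with bounded derivatives. A Fourier series absorbs them into $a$ and $a'$. Let $S_0$ be the resulting average over the cube. We show that $S_0\lle T^{-c_2n^2}$, with $c_2>0$ absolute.

\medskip
\emph{Step 2: differencing.} Let $\tau$ be the fifth derivative of the phase in $(y,y')$, viewed as a multilinear form. We apply the Cauchy--Schwarz inequality once in $y$ and once in $y'$, which removes $a$ and $a'$. Two further Weyl differencings, as for cubic forms in \cite{Da}, give
$$|S_0|^{16}\ll\mathbb E_{y_1,\dots,y_4}\prod_l\big(1+H|\tau(y_1,\dots,y_4,\mathbf e_l)|\big)^{-1}.$$
Here $\mathbf e_l$ runs over the coordinate vectors, and the $y_i$ are integral with entries at most $H$ in absolute value. The vector $y_1$ moves only $\alpha$, and $y_2$ moves only $\beta$. There is no reduction modulo $2\pi$, because $H^5\|\tau\|\ll T^{0.056}=o(H)$. For the same reason the average may be replaced by an integral, and then be majorized by a Gaussian average.

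In the relevant range, $\prod_l(1+|v_l|)^{-1}$ is majorized by a sum of translates of $e^{-|v|^2/2}$ of total weight $\lle1$. The vector $v$ is linear in $y_4$, so the untranslated term has the largest Gaussian mean, by Fourier inversion. Thus
\begin{equation}\label{bias}
|S_0|^{16}\lle\mathbb E\exp\big(iH^5\tau(y_1,\dots,y_5)\big)
\end{equation}
for independent standard Gaussian vectors $y_i$ in their respective spaces. The right side can only grow if we decrease the covariance of one $y_i$. To see this, integrate over $y_i$ first. (This is the real version of the monotonicity of analytic rank; compare \cite{Lo}.) So we may restrict each variable to any real subspace, and shrink it.

\medskip
\emph{Step 3: choice of subspaces.} Let $\mathcal Q(A,B)$ be the mixed second derivative of $\Phi_x$ at the origin, and let $\xi$ be the gradient of $\Phi$ at $x$. From $(1+A)^{-1}(1+B)=1+(B-A)+A^2-AB+\cdots$ we get
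\begin{equation}\label{comm}
\mathcal Q(A,B)-\mathcal Q(B,A)=-\tr\big(\xi(AB-BA)\big).
\end{equation}
We also have the identity
\begin{equation}\label{homog}
\Phi_x(M+A,M+B)=\Phi_x\big((1+M)^{-1}A,(1+M)^{-1}B\big).
\end{equation}

Let $r=\lfloor n/10\rfloor$. Compress the symmetric matrix in the hypothesis to $V$. By interlacing, its $r$ largest eigenvalues still exceed its $r$ smallest ones by $T/Z$. Let $v_i$ and $v_i'$ be corresponding orthonormal eigenvectors. Let $V_0$ be spanned by the $v_i+v_i'$, and $V_5$ by the $v_i-v_i'$. Then the block $V_0\to V_5$ of $\xi$ has all singular values $\gg T/Z$. Choose $V_1,\dots,V_4\subset V$ of dimension $r$ so that all six spaces are mutually orthogonal. Let $\mathsf M_{ij}$ consist of the linear maps $V_j\to V_i$, extended by zero on $V_j^\perp$.

On $\mathsf M_{04}\times\mathsf M_{45}$, the form \eqref{comm} has $r^2$ singular values $\gg T/Z$. So one of $\mathcal Q(A,B)$ and $\mathcal Q(B,A)$ has at least $r^2/2$ such singular values there. We treat the first case; in the second, exchange the roles of $y_1$ and $y_2$.

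Restrict $y_1$ to the directions $(A,0)$ with $A\in\mathsf M_{34}$, and $y_2$ to $(0,B)$ with $B\in\mathsf M_{45}$. For $i=1,2,3$, restrict $y_{i+2}$ to $(M_i,M_i)$ with $M_i\in\mathsf M_{i-1,i}$. By \eqref{homog}, the form $\tau$ becomes $-\mathcal Q(M_1M_2M_3A,B)$. Hence \eqref{bias} gives
$$|S_0|^{16}\lle\mathbb E\exp\big(i\lambda\mathcal Q(M_1M_2M_3A,B)\big),\qquad\lambda\asymp(H/XY)^5\geq T^{0.04}Z/T,$$
for five independent standard Gaussian $r\times r$ matrices.

Such a matrix has $j$ singular values below $\delta$ with probability $\ll\delta^{j^2}$. Take $\delta=T^{-0.01}$ and $j=\lceil r/12\rceil$. Outside an event of probability $\ll\delta^{j^2}$, the product $M_2M_3A$ has at most $r/4$ singular values below $\delta^3$. The phase is then a bilinear form in $(M_1,B)$ with at least $r^2/4$ singular values $\gg T^{0.01}$. A bilinear phase with singular values $s_i$ has Gaussian mean $\prod_i(1+s_i^2)^{-1/2}$. Altogether $|S_0|^{16}\lle T^{-r^2/14400}$, which proves the lemma. \qed

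\medskip
\textbf{Completion of the proof of Theorem \ref{thm1}.} Fix $\theta$ small in terms of $c_1$, put $\eta=\theta^5$, and let $n$ be large in terms of $\theta$. Recall that $\delta_1<n/8$ and $\delta_2\geq\frac32\delta_1$. By Theorem \ref{thm2} we may assume that $\omega=1$ and $E\leq T^{\eta n}$. We take $N=T^{1/2+\eta}$, so that $L=T^{(1+2\eta)n/8}$, and we show that
\begin{equation}\label{goal}
|F(g)|^2\lle T^d/L .
\end{equation}
We use boxes of resolution $1/H$, where $H=T^{1/2+\theta^3}$. Call a box \emph{singular} if at least $\theta n^2$ pairs satisfy $\rho_{ij}\leq1/Z$.

\medskip
\emph{Singular boxes.} By Lemma \ref{boxes} with $s=0$, the $\gamma$ with $\|h(\gamma_g)\|\leq1/(4N)$ have $\sigma$-mass $\lle N^{-d}L^{-1}$. So \eqref{pt} and \eqref{test} give
$$\int_{\|\Re\nu_\varpi-\nu_0\|\leq N}\sigma[\varpi]\dm\lle N^{n-1-d}L^{-1}\prod_{a<b}(N+|(\nu_0)_{ab}|).$$
We cover the range $\|\nu\|\leq PH$ in \eqref{back} by such balls, and insert the result into \eqref{contr}. By \eqref{ms} we have $H^sE^{s/2}\leq T^{2\eta m}$. Hence a box contributes, in absolute value,
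\begin{equation}\label{sing}
\lle\frac{T^d}L\cdot T^{(\theta^3+2\eta)m}\prod_\cO\rho_{ij}^{1/2}\cdot\sup_{\nu,h}\Big(|\phi_\nu(e^h)|\prod_{a<b}\frac{N+|\nu_{ab}|}H\Big).
\end{equation}
Here $\|\nu\|\leq PH$, $\Im\nu\ll1$, and $h$ lies in the support of $\chi_\cB$. The supremum is $\lle1$. So \eqref{sing} is $\lle T^d/L$ if at least $\theta m$ pairs in $\cO$ have $\rho_{ij}\leq1/Z$.

For any other singular box we have $m\leq d-\theta n^2/2$, and at least $m/2$ pairs have $\rho_{ij}>1/Z$. Divide the numbers $\Re\nu_a$ into groups by cutting at all gaps larger than $N$. If one group has at least $(1-\theta/4)n$ members, then the last product in \eqref{sing} is
$$\lle T^{-(\theta^3-\eta)(d-\theta n^2/4)}\leq T^{-(\theta^3+2\eta)m}.$$

Otherwise we merge the groups into two classes, each with at least $\theta n/4$ members. Match the indices of $\nu$ and $h$ in any way, and let $q$ be the number of pairs that have $\rho_{ij}>1/Z$ and meet both classes. Suppose that a pair with $\rho_{ij}>1/Z$ lies inside one class. Then for every $l$ in the other class, one of $\{i,l\}$ and $\{j,l\}$ is counted by $q$. Therefore $(m/2-q)\theta n/4\leq qn$, and so $q\geq\theta m/16$. Thus $\mathcal A(t)\geq\theta m/16$ for $t\geq T^{-1/4}$, and Lemma \ref{decay} gives $\phi_\nu(e^h)\ll T^{-\theta m/128}$. In all cases a singular box contributes $\lle T^d/L$.

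\medskip
\emph{The other boxes.} Take a smooth partition of unity on the support of $f$, with $\ll Z^{6n^2}$ functions $\psi\geq0$ supported in balls of radius $Z^{-6}$. We only need to treat a ball that contains a point $x_0$ of a non-singular box. Let $\nu$ be as in \eqref{super}. Its $\lfloor n/4\rfloor$ largest coordinates exceed its $\lfloor n/4\rfloor$ smallest ones by $T/Z$, since otherwise $E\gg Z^{n^2/9}$. We write $\psi\phi_\nu$ as a superposition of functions to which Lemma \ref{weyl} applies.

Put $\Upsilon(x)=\frac12\log(xx^\top)$. Divide the eigenvalues of $\Upsilon(x_0)$ into blocks by cutting at the indices with $\rho_i>1/Z$. Let $\Pi_l(x)$ be the corresponding spectral projections for $x$ near $x_0$. By the Riesz formula, they are holomorphic and bounded on a complex ball of radius $c/Z$. Let $\mathfrak s$ be the space of traceless symmetric matrices that commute with all $\Pi_l(x_0)$. Its dimension is at most $n+\theta n^2$.

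Let $O(x)$ be the orthogonal factor in the polar decomposition of $\sum_l\Pi_l(x)\Pi_l(x_0)$. Then
$$b(x)=O(x)^{-1}\Upsilon(x)O(x)\in\mathfrak s,\qquad\phi_\nu(x)=\phi_\nu(e^{b(x)}),\qquad\nabla^jb\ll_jZ^j .$$
At $x_0$, the differential of $b$ is the block diagonal part of that of $\Upsilon$. It is therefore bounded and has a bounded right inverse. By Corollary \ref{kernel} we have $\phi_\nu\lle T^{-d/2+O(\theta n^2)}$ within distance $Z^{-5}$ of $x_0$.

Let $\psi_1$ be a smooth bump of radius $Z^{-5}$ at $x_0$, and let $w$ be the density on $\mathfrak s$ of the image of $\psi_1\,dx$ under $b$. After rescaling by $Z^5$, the map $b$ is a small perturbation of its differential. Hence $\psi'=Z^{-5n^2}\psi/(w\circ b)$ satisfies $\nabla^j\psi'\ll_jZ^{6j}$. Put $\Phi_\Xi(x)=\tr(\Xi b(x))$. Fourier inversion on $\mathfrak s$ gives
$$\psi\phi_\nu={\rm const}\cdot Z^{5n^2}\int_{\mathfrak s}I(\Xi)\,\psi'e^{i\Phi_\Xi}\,d\Xi,\qquad I(\Xi)=\int_G\phi_\nu\psi_1e^{-i\Phi_\Xi}\,dx .$$

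The gradient of $\Phi_\Xi$ has size $\asymp\|\Xi\|$, and it varies by $O(\|\Xi\|Z^{-3})$ on the support of $\psi_1$. The gradient of the phase $x\mapsto\nu({\rm Iw}(xk))$ in \eqref{HC} is an orthogonal conjugate of ${\rm diag}(\nu)$. By partial integration, $I(\Xi)\ll_A(T+\|\Xi\|)^{-A}$ unless the gradient of $\Phi_\Xi$ at $x_0$ is within $T/Z^2$ of such a conjugate. The remaining $\Xi$ have measure $\ll T^{n+\theta n^2}$, and Lemma \ref{weyl} applies to them. So all these balls together contribute
$$\lle N^dT^d\cdot T^{-d/2+O(\theta n^2)}\cdot T^{-c_1n^2}=T^{d-c_1n^2+O(\theta n^2)}\leq T^d/L$$
to \eqref{start}, for small $\theta$ and large $n$.

This proves \eqref{goal}. Choosing $\varepsilon$ small in terms of $n$, we obtain Theorem \ref{thm1} with $c_0=\eta$ for all $n$ beyond an absolute bound. The finitely many smaller $n$ were treated in Section \ref{amp}, and we take the minimum of the resulting constants. \qed

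\begin{thebibliography}{BHMM}

\bibitem[Bl]{Bl} V. Blomer, \emph{Density theorems for ${\rm GL}(n)$}, Invent. Math. 232 (2023).

\bibitem[BHMM]{BHMM} V. Blomer, G. Harcos, P. Maga, D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for ${\rm GL}(n)$ and generalized spherical functions}, arXiv:2609.19121.

\bibitem[BM1]{BM1} V. Blomer, P. Maga, \emph{The sup-norm problem for ${\rm PGL}(4)$}, arXiv:1404.4331.

\bibitem[BM2]{BM2} V. Blomer, P. Maga, \emph{Subconvexity for sup-norms of automorphic forms on ${\rm PGL}(n)$}, arXiv:1405.6691.

\bibitem[BP]{BP} V. Blomer, A. Pohl, \emph{The sup-norm problem on the Siegel modular space of rank two}, Amer. J. Math. 138 (2016).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BT]{BT} F. Brumley, N. Templier, \emph{Large values of cusp forms on ${\rm GL}(n)$}, arXiv:1411.4317.

\bibitem[COU]{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).

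\bibitem[Da]{Da} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem[EMM]{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[Gi]{Gi} N. Gillman, \emph{Explicit subconvexity savings for sup-norms of cusp forms on ${\rm PGL}_n(\R)$}, arXiv:1904.12554.

\bibitem[GPRY]{GPRY} P. Gressman, L. Pierce, J. Roos, P.-L. Yung, \emph{A new type of superorthogonality}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem[He]{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[HNRR]{HNRR} R. Holowinsky, K. Nowland, G. Ricotta, E. Royer, \emph{On the sup-norm of ${\rm SL}_3$ Hecke--Maass cusp forms}, Publ. Math. Besan\c{c}on 2019/2, 53--80.

\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

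\bibitem[KKLM]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss, G. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).

\bibitem[La]{La} L. Langen, \emph{Uniform bounds on the Dunkl kernel}, arXiv:2607.02176.

\bibitem[Lo]{Lo} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019).

\bibitem[Ma1]{Ma1} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.

\bibitem[Ma2]{Ma2} S. Marshall, \emph{$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions}, arXiv:1106.0534.

\bibitem[Op]{Op} E. Opdam, \emph{Harmonic analysis for certain representations of graded Hecke algebras}, Acta Math. 175 (1995).

\bibitem[RJ]{RJ} M. R\"osler, M. de Jeu, \emph{Asymptotic analysis for the Dunkl kernel}, arXiv:math/0202083.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Letter to Morawetz}, 2004.

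\bibitem[Sch]{Sch} B. Schapira, \emph{Contributions to the hypergeometric function theory of Heckman and Opdam: sharp estimates, Schwartz space, heat kernel}, arXiv:math/0605045.

\bibitem[Ti]{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem[YC]{YC} Y. Yomdin, G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
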